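\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\pr{\mathsf{P}}
\def\ep{\mathsf{E}}
\def\Q{\mathsf{Q}}
\def\Var{\mathsf{Var}}
\def\cI{\mathcal I}
\def\cV{\mathcal V}
\def\cK{\mathcal K}
\def\cZ{\mathcal Z}
\def\cH{\mathcal H}

\begin{document}

\title{\bf Exact small ball asymptotics and Chung-type integral tests for $m$-fold weighted integrated fractional processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B_H$ be a fractional Brownian motion of order $H\in(0,1)$. We prove that, as $\epsilon\to0$,
$$\pr\Big(\sup_{0\le t\le1}|B_H(t)|\le\epsilon\Big)\sim C_H\,\epsilon^{(H-1/2)^2/(2H)}\exp\big\{-\kappa_H(a_H/\epsilon)^{1/H}\big\},$$
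where $0<C_H<\infty$, $a_H$ is explicit, and $\kappa_H$ is the small ball constant of the Riemann--Liouville process. A formula of the same form, with an explicit power of $\epsilon$, is proved for the $m$-fold weighted integrals of fractional Brownian motions and Riemann--Liouville processes, in every $L^q$-norm, $1\le q\le\infty$, and for every admissible power weight. In the sup-norm only the leading term of the logarithm was known. We deduce an explicit integral test and the second term in the Chung-type law of the iterated logarithm, and apply them to the randomized play-the-winner rule. The proof exchanges the futures of two optimally controlled processes driven by one Brownian motion.
\end{abstract}

\section{Introduction and main results}

Write $B_H$ for the centered Gaussian process with $B_H(0)=0$ and $\ep(B_H(t)-B_H(s))^2=|t-s|^{2H}$, where $0<H<1$, and put $B=B_{1/2}$. The small values of the Brownian supremum are completely understood. One has
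$$\pr\Big(\sup_{0\le t\le1}|B(t)|\le\epsilon\Big)\sim\frac4\pi e^{-\pi^2/(8\epsilon^2)},$$
and the integral test of Chung \cite{Chung} decides which functions eventually stay below $\sup_{t\le T}|B(t)|$. Our aim is to prove results of this precision for $B_H$ and its weighted integrals.

The model process is the Riemann--Liouville process
$$W_\lambda(t)=\frac1{\Gamma(\lambda+1/2)}\int_0^t(t-s)^{\lambda-1/2}dB(s),\qquad\lambda>0.$$
For $1\le q\le\infty$ there is a constant $0<\kappa(\lambda,q)<\infty$ with
\begin{equation}\label{kappa}
\lim_{\epsilon\to0}\epsilon^{1/\lambda}\log\pr\big(\|W_\lambda\|_{L^q[0,1]}\le\epsilon\big)=-\kappa(\lambda,q);
\end{equation}
see Li and Linde \cite{LL} for $q=\infty$ and Lifshits and Simon \cite{LS} in general. We write $\kappa_\lambda=\kappa(\lambda,\infty)$ and $a_H=(\Gamma(2H+1)\sin\pi H)^{1/2}$.

For $\gamma>0$ and $\bm\alpha=(\alpha_1,\ldots,\alpha_m)$, set
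$$I_\gamma w(t)=\frac1{\Gamma(\gamma)}\int_0^t(t-s)^{\gamma-1}w(s)ds,\qquad J_{\alpha_i}w(t)=\int_0^ts^{-\alpha_i}w(s)ds,$$
and $J_{m,\bm\alpha}=J_{\alpha_m}\circ\cdots\circ J_{\alpha_1}$. Both $I_0$ and $J_{0,\bm\alpha}$ are the identity, and $I=I_1$. Throughout, $(X_0,\lambda,D)$ is one of the triples
$$\big(a_H^{-1}I_\gamma B_H,\ H+\gamma,\ (H-\tfrac12)^2\big),\ \ \gamma\ge0,\qquad\text{or}\qquad(W_\lambda,\ \lambda,\ 0),\ \ \lambda>0.$$
Let $m\ge0$, $A_0=0$ and $A_i=\alpha_1+\cdots+\alpha_i$, and assume $A_i<\lambda+i$ for $1\le i\le m$. Put
$$\tau=\lambda+m,\qquad R(t)=t^{A_m-\alpha}J_{m,\bm\alpha}(X_0)(t),\qquad M(T)=\sup_{0<t\le T}|R(t)|.$$
We write $\log_2=\log\log$ and $\log_3=\log\log\log$. The main theorem of Zhang \cite[Theorem 1.1]{Zhang} states that, for $\alpha<\tau$,
\begin{equation}\label{zhang}
\lim_{\epsilon\to0}\epsilon^{1/\tau}\log\pr(M(1)\le\epsilon)=-\frac{\kappa_\tau}{1-\alpha/\tau},\qquad
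\liminf_{T\to\infty}\frac{(\log_2T)^\tau}{T^{\tau-\alpha}}M(T)=\Big(\frac{\kappa_\tau}{1-\alpha/\tau}\Big)^\tau\ \ a.s.
\end{equation}
Our first theorem gives the asymptotics of the probability itself.

\begin{theorem}\label{th1}
Let $1\le q\le\infty$ and $\alpha<\tau+1/q$. Put
\begin{equation}\label{theta}
\mu=1-\frac{\alpha}{\tau+1/q},\qquad
\theta=\frac1{2\mu}\Big(D+\sum_{i=1}^mA_i\Big)-\frac{(2\tau+1)^2}{16}\Big(\frac1\mu-1\Big).
\end{equation}
There are constants $0<C<\infty$ and $\delta_0>0$, depending on the parameters, such that the following hold as $\epsilon\to0$. If $q=\infty$, then
\begin{equation}\label{sup}
\pr(M(1)\le\epsilon)=C\epsilon^{\theta/\tau}\exp\Big\{-\frac{\kappa_\tau}{\mu}\epsilon^{-1/\tau}\Big\}\big(1+O(\epsilon^{\delta_0})\big).
\end{equation}
If $q<\infty$, then
\begin{equation}\label{Lq}
\pr\big(\|R\|_{L^q[0,1]}\le\epsilon\big)\sim C\epsilon^{(\theta+1/2)/\tau}\exp\Big\{-\frac{\kappa(\tau,q)}{\mu^{1+1/(q\tau)}}\epsilon^{-1/\tau}\Big\}.
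\end{equation}
\end{theorem}

The range of $\alpha$ cannot be enlarged, since the norm is a.s.\ infinite for $\alpha\ge\tau+1/q$. Logarithmic asymptotics for $B_H$ are due to Li and Linde \cite{LL} and Shao \cite{Shao} and, with weights, to Lifshits and Linde \cite{LifL}. The $L^q$ results of \cite{Zhang} and the recent estimates for related processes in \cite{LTW,TWY} are also logarithmic. Non-logarithmic formulas are available in two settings. For $q=2$ they come from eigenvalue asymptotics; see Chigansky and Kleptsyna \cite{CK} for $B_H$, and the survey of Nazarov and Petrova \cite{NP} for $W_\lambda$ and for weighted and integrated Brownian motions. For Brownian motion and related diffusions they come from Markov methods and Girsanov's theorem; see Novikov \cite{Nov} and Fatalov \cite{Fat}. To our knowledge, \eqref{sup} and \eqref{Lq} with $q\ne2$ are new already for $R=a_H^{-1}B_H$, for every $H\ne1/2$.

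The second theorem sharpens the almost sure statement in \eqref{zhang}.

\begin{theorem}\label{th2}
Let $\alpha<\tau$, and let $\mu,\theta$ be given by \eqref{theta} with $q=\infty$. Let $\psi$ be a function on $[1,\infty)$ such that $\inf\psi>0$ and $T^{\tau-\alpha}\psi(T)^{-\tau}$ is non-decreasing. Then
$$\pr\big(M(T)\le T^{\tau-\alpha}\psi(T)^{-\tau}\text{ for arbitrarily large }T\big)=0\ \text{ or }\ 1$$
according as
\begin{equation}\label{test}
\int_1^\infty\psi(t)^{1-\theta}\exp\Big\{-\frac{\kappa_\tau}\mu\psi(t)\Big\}\frac{dt}t
\end{equation}
converges or diverges. In particular,
\begin{equation}\label{second}
\limsup_{T\to\infty}\frac1{\log_3T}\bigg\{\frac{\kappa_\tau}{\mu}\Big(\frac{T^{\tau-\alpha}}{M(T)}\Big)^{1/\tau}-\log_2T\bigg\}=2-\theta\quad a.s.
\end{equation}
\end{theorem}

Talagrand \cite{Tal} found a test for $B_H$ whose integrand contains the small ball probability as an unknown function. Tests of that kind were later proved for other processes; see Lyu, Wang and Wang \cite{LWW} and the references there. Logarithmic estimates do not suffice to evaluate those integrals at the scale of \eqref{second}.

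Both theorems follow from a result on self-similar processes. Let $X$ be a centered Gaussian process, self-similar of index $\tau>0$, with continuous paths on $(0,\infty)$. We call $U(y)=e^{-\tau y}X(e^y)$ its Lamperti transform, and suppose that $\ep U(0)U(y)=\int e^{i\xi y}f(\xi)d\xi$. For $W_\tau$ the spectral density is
$$f_\tau(\xi)=\frac{|g_\tau(i\xi)|^2}{2\pi},\qquad g_\tau(z)=\frac{\Gamma(z+1/2)}{\Gamma(z+\tau+1)}.$$
We use the following condition.
\begin{itemize}
\item[(A)] There are $\delta>0$ and a real $h\in C^2[0,\infty)$ with $|h(y)|+|h'(y)|+|h''(y)|\le Ce^{-\delta y}$ such that
$$\log\frac{f(\xi)}{f_\tau(\xi)}=2\int_0^\infty h(y)\cos(\xi y)\,dy.$$
\end{itemize}

\begin{theorem}\label{th3}
If $X$ satisfies {\rm(A)}, then the conclusions of Theorems \ref{th1} and \ref{th2} hold for $R=X$, with $\alpha=0$, $\mu=1$ and
$$\theta=\frac{h(0)}2=\frac1{4\pi}\int_{-\infty}^\infty\log\frac{f(\xi)}{f_\tau(\xi)}\,d\xi.$$
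\end{theorem}

We record three cases of \eqref{sup}. The last is the process studied by Dunker, Li and Linde \cite{DLL}.

\begin{corollary}
For $0<H<1$, $\lambda>0$ and $\alpha<3/2$, with finite positive constants $C$,
\begin{align*}
\pr\Big(\sup_{t\le1}|B_H(t)|\le\epsilon\Big)&\sim C\epsilon^{(H-1/2)^2/(2H)}\exp\{-\kappa_H(a_H/\epsilon)^{1/H}\},\\
\pr\Big(\sup_{t\le1}|W_\lambda(t)|\le\epsilon\Big)&\sim C\exp\{-\kappa_\lambda\epsilon^{-1/\lambda}\},\\
\pr\Big(\sup_{t\le1}\Big|\int_0^ts^{-\alpha}B(s)ds\Big|\le\epsilon\Big)&\sim C\epsilon^{-\alpha/(9-6\alpha)}\exp\Big\{-\frac{\kappa_{3/2}}{1-2\alpha/3}\epsilon^{-2/3}\Big\}.
\end{align*}
The right-hand side of \eqref{second} equals $2-\frac12(H-\frac12)^2$, $2$ and $2+\alpha/(6-4\alpha)$, respectively.
\end{corollary}

\begin{remark}
We do not evaluate $\kappa_\tau$ or $C$ in closed form. The exponent $\theta$ involves neither of them. Unlike the constants in \eqref{zhang}, it distinguishes $a_H^{-1}B_H$ from $W_H$ and depends on the inner weights $\alpha_i$.
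\end{remark}

The main step is Proposition \ref{exchange}. We write two small ball probabilities as values of control problems and drive both optimal controls by one Brownian motion. This device is taken from the stochastic proofs of the Pr\'ekopa--Leindler inequality by Borell \cite{Bor00} and Lehec \cite{Leh}. There the two paths are averaged with a constant weight. Here the weight moves from $0$ to $1$ in time, so that the paths exchange their futures. The exchange has a negligible cost, except for an It\^o correction which produces $\theta$.

Section \ref{s2} derives the integral test in Theorem \ref{th3} from the small ball formula. Section \ref{s3} proves that formula, without using the test, and deduces Theorems \ref{th1} and \ref{th2}. Section \ref{s4} contains the application.

\section{Laws of the iterated logarithm}\label{s2}

In Sections \ref{s2}--\ref{s32}, $X$ satisfies (A), $\theta=h(0)/2$ and $\beta=\tau+1/2$. The letters $c,C$ denote positive constants which may change from line to line. Since $f/f_\tau$ lies between two positive constants, the covariances satisfy
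\begin{equation}\label{cov}
c\,\mathrm{Cov}(W_\tau)\le\mathrm{Cov}(X)\le C\,\mathrm{Cov}(W_\tau)\quad\text{as quadratic forms.}
\end{equation}
We shall use two standard facts on a centered Gaussian element $G$ and a closed symmetric convex set $A$. First, $\pr(G+x\in A)\le\pr(G\in A)$ for all $x$ (Anderson \cite{And}). Second, $r\mapsto\pr(G\in rA)$ is log-concave (Borell \cite{Bor74}).

We begin with a causal representation of $X$. Let $\widehat w(z)=\int_0^\infty e^{-zy}w(y)dy$, and define
$$v=\sum_{n\ge1}\frac{h^{*n}}{n!},\qquad k=\sum_{n\ge1}\frac{(-1)^nh^{*n}}{n!}.$$
Then $1+\widehat v=e^{\widehat h}$, $1+\widehat k=e^{-\widehat h}$ and $k(0)=-2\theta$. We have $|h^{*n}(y)|\le C^ny^{n-1}e^{-\delta y}/(n-1)!$ and $(h*w)'=h(0)w+h'*w$. So, after decreasing $\delta$, both $v$ and $k$ have the smoothness and decay required of $h$ in (A). For $0<s\le t$ put
$$v(t,s)=(ts)^{-1/2}v(\log(t/s)),\qquad k(t,s)=(ts)^{-1/2}k(\log(t/s)).$$
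Fix $\eta$ with $\max\{0,1-\beta,\frac12-\delta\}<\eta<\frac12$. Let $\cH=\{Iw:w\in L^2[0,2]\}$ be the Cameron--Martin space, and let $\cZ$ be its closure in the $\eta$-H\"older norm $\|\cdot\|_\eta$. Brownian paths belong to $\cZ$. For $Z\in\cH$ define
$$\cI Z=I_\beta(Z'),\qquad VZ(t)=\int_0^tv(t,s)dZ(s),\qquad KZ(t)=\int_0^tk(t,s)dZ(s),$$
and $\cV Z=Z+I(VZ)$, $\cK Z=Z+I(KZ)$. These operators are causal: the value at time $t$ depends only on $Z|_{[0,t]}$. The horizon $2$ can be replaced by any other.

\begin{lemma}\label{rep}
The operator $\cI$ extends to a bounded operator $\cZ\to C[0,2]$. The operators $\cV$ and $\cK$ extend to bounded, mutually inverse operators on $\cZ$. Moreover $\cI B=W_\tau$, the process $\cI\cV B$ has the law of $X$, and $\ep(\cV B(t)-\cV B(s))^2\le C|t-s|$.
\end{lemma}

\noindent{\bf Proof.} Integration by parts gives
\begin{align}
\Gamma(\beta)\,\cI Z(t)&=t^{\beta-1}Z(t)-(\beta-1)\int_0^t(t-s)^{\beta-2}(Z(t)-Z(s))ds,\nonumber\\
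KZ(t)&=-\frac{2\theta}tZ(t)-\int_0^t\partial_sk(t,s)Z(s)ds,\label{K}
\end{align}
and a similar formula for $V$. We use these as definitions on $\cZ$. Since $\eta>1-\beta$, $\cI$ is bounded. Since $|\partial_sk(t,s)|\le Ct^{-1/2-\delta}s^{\delta-3/2}$ and $\eta>\frac12-\delta$, we get $|KZ(t)|\le C\|Z\|_\eta t^{\eta-1}$. Hence $\cK$, and likewise $\cV$, is bounded in $\|\cdot\|_\eta$.

The isometry $w\mapsto e^{y/2}w(e^y)$ of $L^2(0,\infty)$ onto $L^2(\mathbb R)$ turns the kernels $v(t,s)$ and $k(t,s)$ into convolutions with $v$ and $k$. Thus $\cV$ and $\cK$ are bounded and mutually inverse on $\cH$, and by density on $\cZ$. Boundedness on $\cH$ gives the increment bound. The same isometry turns $w\mapsto e^{-\tau y}I_\beta w(e^y)$ into convolution with $e^{-y/2}(1-e^{-y})^{\beta-1}/\Gamma(\beta)$, $y>0$, whose Laplace transform is $g_\tau$. So the Lamperti transform of $\cI\cV B$ is stationary with spectral density $f_\tau(\xi)|e^{\widehat h(i\xi)}|^2=f(\xi)$. $\Box$

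\medskip
From now on $X=\cI\cV B$.

\medskip
\noindent{\bf Proof of the integral test in Theorem \ref{th3}.} We use a second moment argument on a grid, as in \cite{Tal}. Let $M(t)=\sup_{s\le t}|X(s)|$ and $p(x)=\pr(M(x)\le1)$, so that $\pr(M(t)\le\ell^\tau)=p(t/\ell)$. The function $p$ is positive, non-increasing and, by log-concavity in the radius, continuous. By \eqref{sup} for $X$,
\begin{equation}\label{p}
c\le p(x)(1+x)^{\theta}e^{\kappa_\tau x}\le C,\quad\text{and }\log p\text{ is uniformly continuous on }[0,\infty).
\end{equation}
The function $\ell(t)=t/\psi(t)$ is non-decreasing. Put $t_1=1$, $t_{n+1}=t_n+\ell(t_n)$, $\ell_n=\ell(t_n)$, $\psi_n=\psi(t_n)$ and $E_n=\{M(t_n)\le\ell_n^\tau\}$. Then $t_n\to\infty$ and $\pr(E_n)=p(\psi_n)$. On $[t_n,t_{n+1}]$,
$$\psi_{n+1}-1\le t_n/\ell_{n+1}\le\psi(t)\le\psi_n+1.$$
By \eqref{p}, $xp(x)\ge c\,yp(y)$ whenever $\inf\psi\le x\le y$. Also $\log(t_{n+1}/t_n)\ge1/(\psi_n+1)$. Therefore
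$$c\,p(\psi_n)\le\int_{t_n}^{t_{n+1}}\psi(t)p(\psi(t))\frac{dt}t\le p(t_n/\ell_{n+1})\le Cp(\psi_{n+1}).$$
So \eqref{test} converges if and only if $\sum\pr(E_n)$ does.

If $M(t)\le\ell(t)^\tau$ for some $t\in[t_n,t_{n+1}]$, then $M(t_n)\le\ell_{n+1}^\tau$. This event has probability $p(t_n/\ell_{n+1})\le C\pr(E_{n+1})$. The Borel--Cantelli lemma settles the convergent case.

Suppose now that $\sum\pr(E_n)=\infty$. Fix a large $L$, and call a pair $i<j$ distant if
$$(t_j/t_i)^{1/2-\eta}\ge L^2\psi_j^{1+\tau}.$$
For such a pair let $X^{(1)}=\cI\cV B(\cdot\wedge t_i)$ and $X^{(2)}=X-X^{(1)}$. The process $X^{(2)}$ is independent of $(E_i,X^{(1)})$. By Anderson's inequality,
$$\pr(E_i\cap E_j)\le\pr(E_i)\,\pr\Big(\sup_{t\le t_j}|X^{(2)}(t)|\le\ell_j^\tau\Big).$$
Scaling and Lemma \ref{rep} give $\ep\sup_{t\le t_j}|X^{(1)}(t)|\le Ct_j^\tau(t_i/t_j)^{1/2-\eta}$. So this supremum is at most $\ell_j^\tau/(L\psi_j)$ with probability at least $1-C/L$. By independence,
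$$\Big(1-\frac CL\Big)\pr\Big(\sup_{t\le t_j}|X^{(2)}(t)|\le\ell_j^\tau\Big)\le p\Big(\psi_j\big(1+\tfrac1{L\psi_j}\big)^{-1/\tau}\Big).$$
The argument of $p$ differs from $\psi_j$ by at most $1/(\tau L)$. By \eqref{p}, all distant pairs satisfy
\begin{equation}\label{far}
\pr(E_i\cap E_j)\le(1+\varepsilon_L)\pr(E_i)\pr(E_j),\qquad\text{where }\varepsilon_L\to0\text{ as }L\to\infty.
\end{equation}

For the other pairs we need two estimates. By \eqref{cov}, $\Var(X(t)\mid X(s),s\le t-\ell)\ge c\ell^{2\tau}$ for $0<\ell\le t$. Successive conditioning at the times $t_i+\ell_j,t_i+2\ell_j,\ldots$ gives
\begin{equation}\label{near}
\pr(E_i\cap E_j)\le C\pr(E_i)e^{-c(t_j-t_i)/\ell_j}.
\end{equation}
Since $t_{j+1}/t_j=1+1/\psi_j$, we also have, for $n\ge1$ and $\Theta\ge1$,
\begin{equation}\label{count}
\#\{j:x\le t_j\le\Theta x,\ \psi_j\le n\}\le1+2n\log\Theta.
\end{equation}
Divide the non-distant pairs into three classes.
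\begin{itemize}
\item[(a)] $t_j\ge2t_i$. The bound \eqref{near} is at most $C\pr(E_i)e^{-c\psi_j/2}$. For fixed $i$, \eqref{count} shows that at most $C_Ln\log(n+1)$ such $j$ have $\psi_j\in(n-1,n]$. So the sum over $j$ is at most $C_L\pr(E_i)$.
\item[(b)] $t_j<2t_i$ and $\psi_j\ge\psi_i/2$. Then $\ell_j\le4\ell_i$ and $t_j-t_i\ge(j-i)\ell_i$. By \eqref{near}, the sum over $j$ is at most $C\pr(E_i)$.
\item[(c)] $t_j<2t_i$ and $\psi_j<\psi_i/2$. By \eqref{p}, $\pr(E_i\cap E_j)\le p(\psi_i)\le Ce^{-c\psi_i}\pr(E_j)$. For fixed $j$, \eqref{count} shows that the sum over $i$ is at most $C\pr(E_j)$.
\end{itemize}
With $S_n=\sum_{i\le n}\pr(E_i)$, these bounds and \eqref{far} give
$$\sum_{i,j\le n}\pr(E_i\cap E_j)\le(1+\varepsilon_L)S_n^2+C_LS_n.$$
The Kochen--Stone lemma \cite{KS} yields $\pr(E_n\text{ i.o.})\ge1/(1+\varepsilon_L)$. Letting $L\to\infty$ proves the test.

Finally, take $\kappa_\tau\psi(t)=\log_2t+x\log_3t$ for large $t$. Then \eqref{test} converges exactly when $x>2-\theta$, which gives \eqref{second}. $\Box$

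\section{Small ball probabilities}\label{s3}

\subsection{An exchange inequality and the sup-norm}

For $q<\infty$ let $\Phi(x)=|x|^q$. For $q=\infty$ let $\Phi=0$ on $[-1,1]$ and $\Phi=+\infty$ elsewhere. Define
$$\Lambda_X(T)=-\log\ep\exp\Big\{-\int_0^T\Phi(X(t))dt\Big\},\qquad\Lambda=\Lambda_{W_\tau}.$$
For $q=\infty$ this is $-\log\pr(\sup_{t\le T}|X(t)|\le1)$.

\begin{proposition}\label{free}
There are $\kappa^*>0$, depending only on $\tau$ and $q$, and constants $c_X\in\mathbb R$, $\delta_1>0$ such that
$$\Lambda_X(T)=\kappa^*T+\theta\log T+c_X+O(T^{-\delta_1})\quad\text{as }T\to\infty.$$
\end{proposition}

This will follow from the next estimate.

\begin{proposition}\label{exchange}
There are $C,\delta_1>0$ such that, for all $T\ge1$, $0\le a\le\frac12$ and $b,b'\in[1,2]$,
\begin{equation}\label{ex}
\Big|\Lambda_X(b'T)-\Lambda_X(bT)-\Lambda((b'-a)T)+\Lambda((b-a)T)-\theta\log\frac{b'}b\Big|\le CT^{-\delta_1}.
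\end{equation}
\end{proposition}

We need four lemmas. Constants in this subsection do not depend on $T,a,b,b'$, and $\|\cdot\|_2$ is the $L^2$-norm of a random variable. For measurable $F:\cZ\to[0,\infty]$ with $\ep e^{-F(B)}>0$, let $\Q_F$ be the probability measure with density proportional to $e^{-F}$ with respect to Wiener measure.

\begin{lemma}\label{control}
{\rm(i)} If $B$ is a Brownian motion in some filtration and $u$ is progressively measurable with $\ep\int_0^2u^2dt<\infty$, then
$$-\log\ep e^{-F(B)}\le\ep\Big[F(B+Iu)+\frac12\int_0^2u^2dt\Big].$$
{\rm(ii)} Given $F_1$ and $F_2$, there is a filtered space carrying one Brownian motion $B$ and two such processes $u_1,u_2$ for which $B+Iu_i$ has law $\Q_{F_i}$ and equality holds in {\rm(i)} for $(F_i,u_i)$, $i=1,2$.
\end{lemma}

\noindent{\bf Proof.} Let $\mathrm{Ent}$ denote entropy relative to Wiener measure. Then $-\log\ep e^{-F(B)}\le\int Fd\Q+\mathrm{Ent}(\Q)$ for all $\Q$, with equality at $\Q_F$. We use two results of F\"ollmer, in the form given by Lehec \cite[Proposition 1 and Theorem 2]{Leh}. The law of $B+Iu$ has entropy at most $\frac12\ep\int u^2$. Every law of finite entropy can be realized as that of $B+Iu$, on a suitable filtered space, with equality. This proves (i), and (ii) for each $i$ separately.

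To combine the two realizations, use the Yamada--Watanabe construction: make $Iu_1$ and $Iu_2$ conditionally independent given $B$. The conditional law of $Iu_i|_{[0,t]}$ given $B$ depends only on $B|_{[0,t]}$. The same is then true of the pair. Hence $B$ is a Brownian motion in the joint filtration. $\Box$

\medskip
Put $\Phi_T(x)=T\Phi(T^\tau x)$ and $S_aZ(t)=Z(t\vee a)-Z(a)$, and define
$$F^1_b(Z)=\int_0^b\Phi_T(\cI\cV Z(t))dt,\qquad F^2_b(Z)=\int_0^b\Phi_T(\cI S_aZ(t))dt.$$
The process $\cI S_aB$ vanishes on $[0,a]$ and is a shifted copy of $W_\tau$ afterwards. By self-similarity,
\begin{equation}\label{scale}
-\log\ep e^{-F_b^1(B)}=\Lambda_X(bT),\qquad-\log\ep e^{-F_b^2(B)}=\Lambda((b-a)T).
\end{equation}
Fix an integer $n>\beta$, and set
$$\delta_1=\frac{2\tau(1-2\eta)}{2n+1},\qquad\omega=T^{-\delta_1/2}.$$
We call a process $Y$ \emph{small on} $[0,b]$ if $\|Y(t)\|_2\le C\omega t^\eta$ for $0\le t\le b$.

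\begin{lemma}\label{small}
If $Z$ has law $\Q_{F^1_b}$, then $\cV Z$ is small on $[0,b]$. If $Z$ has law $\Q_{F^2_b}$, then $S_aZ$ is small on $[0,b]$.
\end{lemma}

\noindent{\bf Proof.} Let $F$ be the functional in question, let $Y$ be $\cV Z$ or $S_aZ$, and let $x=\cI Y$. By \eqref{cov}, Anderson's inequality and \eqref{kappa} with $q=\infty$, we have $\pr(\sup_{t\le2T}|X(t)|\le1)\ge e^{-CT}$, and the same holds for $W_\tau$. So both quantities in \eqref{scale} are at most $CT$, and $\Q_F(F>CT+y)\le e^{-y}$ for $y\ge0$. For $q<\infty$ we have $F=T^{1+q\tau}\int_0^b|x|^q$, and therefore
\begin{equation}\label{L1}
\Big\|\int_0^b|x(t)|dt\Big\|_2\le CT^{-\tau}.
\end{equation}
For $q=\infty$, \eqref{L1} is immediate.

Under a centered Gaussian measure, a symmetric slab is positively correlated with every closed symmetric convex set. This is the Khatri--\v Sid\'ak inequality, a special case of Royen's theorem \cite{Roy}. Now $e^{-F}=\int_0^\infty\bm1_{\{F\le y\}}e^{-y}dy$ is a mixture of indicators of such sets. So every continuous linear functional has a second moment under $\Q_F$ which is at most its Wiener variance. By Lemma \ref{rep},
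\begin{equation}\label{inc}
\|Y(t)-Y(s)\|_2\le C|t-s|^{1/2}.
\end{equation}

Extend $Y$ by zero to negative times. Fix a probability density $\chi\in C_c^\infty(0,1)$, and for $0<\varepsilon\le1$ let $Y_\varepsilon(t)=\int\chi(y)Y(t-\varepsilon y)dy$. We have $I_nY=I_{n+1-\beta}x$, first on $\cH$ and then by density. Integrating by parts $n$ times gives $|Y_\varepsilon(t)|\le C\varepsilon^{-n}\int_0^b|x|$ for $t\le b$. With \eqref{L1} and \eqref{inc},
$$\|Y(t)\|_2\le C(\varepsilon^{1/2}+\varepsilon^{-n}T^{-\tau}).$$
Take $\varepsilon=T^{-2\tau/(2n+1)}$ and use \eqref{inc} with $s=0$. This gives $\|Y(t)\|_2\le C\min(t,\varepsilon)^{1/2}\le C\varepsilon^{1/2-\eta}t^\eta=C\omega t^\eta$. $\Box$

\begin{lemma}\label{ito}
Let $Y$ be adapted, with paths in $\cZ$, and small on $[0,b]$. Suppose that $dY=dB+\zeta dt$ on $[\frac12,b]$, with $\ep\int_{1/2}^b\zeta^2dt<\infty$.

{\rm(i)} If $L$ is adapted and absolutely continuous on $[\frac12,b]$, with $\|L(t)\|_2+\|L'(t)\|_2\le C\omega$, then $\ep\int_{1/2}^bL\zeta\,dt=O(\omega^2)$.

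{\rm(ii)} We have
$$\frac12\ep\int_{1/2}^b(\zeta+KY)^2dt=\frac12\ep\int_{1/2}^b\zeta^2dt+\theta\log(2b)+O(\omega^2).$$
\end{lemma}

\noindent{\bf Proof.} (i) The integral against $dB$ has mean zero. So the expectation equals
$$\ep\int_{1/2}^bL\,dY=\ep\Big[LY\big|_{1/2}^b-\int_{1/2}^bL'Y\,dt\Big]=O(\omega^2).$$

(ii) By \eqref{K}, $KY(t)=-2\theta Y(t)/t+L(t)$, where $L(t)=-\int_0^t\partial_sk(t,s)Y(s)ds$. For $\frac12\le t\le2$, both $\partial_sk$ and $\partial_t\partial_sk$ are $O(s^{\delta-3/2})$. Since $\delta+\eta>\frac12$, $L$ satisfies the hypothesis of (i). In particular $\|KY(t)\|_2\le C\omega$ on $[\frac12,b]$. For the remaining cross term, It\^o's formula gives
$$\ep\int_{1/2}^b\frac{-2\theta}tY\zeta\,dt=\ep\int_{1/2}^b\frac{-\theta}t\big(d(Y^2)-dt\big)=\theta\log(2b)+O(\omega^2).\qquad\Box$$

The last lemma describes multiplication of a path by a smooth function. Fix a smooth $\phi:\mathbb R\to[0,1]$ with $\phi=0$ on $(-\infty,0.6]$ and $\phi=1$ on $[0.9,\infty)$. For $Z\in\cZ$ we read $\int_0^t\phi\,dZ$ as $\phi(t)Z(t)-I(\phi'Z)(t)$.

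\begin{lemma}\label{comm}
There is a smooth kernel $N(t,s)$ on $\{s\le t\}$, vanishing when $t<0.6$ and when $s>0.9$, such that for all $Z\in\cZ$
\begin{equation}\label{prod}
\phi\cdot\cI Z=\cI\Big(\int_0^\cdot\phi\,dZ+Ir\Big),\qquad r(t)=\beta\phi'(t)Z(t)-\int_0^t\partial_sN(t,s)Z(s)ds.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} For $y>0$ put $w_s(y)=(\phi(s+y)-\phi(s))y^{\beta-1}/\Gamma(\beta)$. Then
$$I_{n-\beta}w_s(y)=\frac{y^{n-1}}{\Gamma(\beta)\Gamma(n-\beta)}\int_0^1(1-x)^{n-\beta-1}x^{\beta-1}\big(\phi(s+xy)-\phi(s)\big)dx.$$
The right-hand side is smooth in $(s,y)$ and equals $\beta\phi'(s)y^n/n!+O(y^{n+1})$. Let $N(s+y,s)$ be its $n$th derivative in $y$. Then $N(s,s)=\beta\phi'(s)$, and $N(t,s)=0$ if $\phi$ is constant near $[s,t]$. Moreover $I_nN(s+\cdot,s)=I_{n-\beta}w_s$. As $I_{n-\beta}$ is injective, $I_\beta N(s+\cdot,s)=w_s$, that is,
$$(\phi(t)-\phi(s))(t-s)^{\beta-1}=\int_s^t(t-x)^{\beta-1}N(x,s)dx.$$
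For $Z\in\cH$, integrate this against $dZ(s)$ and apply Fubini's theorem. We obtain \eqref{prod} with $r(t)=\int_0^tN(t,s)dZ(s)$, and integration by parts gives the stated form of $r$. Both sides of \eqref{prod} are continuous in $Z\in\cZ$, so the identity extends. $\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{exchange}.} Since $b$ and $b'$ may be interchanged, it suffices to prove
\begin{equation}\label{goal}
\Lambda_X(b'T)+\Lambda((b-a)T)\le\Lambda_X(bT)+\Lambda((b'-a)T)+\theta\log\frac{b'}b+C\omega^2.
\end{equation}

\emph{Step 1: the optimal pair.} Apply Lemma \ref{control}(ii) to $F^1_b$ and $F^2_{b'}$. Put
$$Y_1=\cV(B+Iu_1),\qquad Y_2=S_a(B+Iu_2),\qquad x_i=\cI Y_i,\qquad Z=Y_2-Y_1.$$
By Lemma \ref{small}, $Y_1$ is small on $[0,b]$, $Y_2$ is small on $[0,b']$, and $Z$ is small on $[0,1]$. Since $\cK Y_1=B+Iu_1$, on $[\frac12,2]$ we have
$$dY_i=dB+\zeta_idt,\qquad\zeta_1=u_1-KY_1,\qquad\zeta_2=u_2.$$
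The Brownian terms cancel in $Z$. So $Z$ is absolutely continuous on $[\frac12,2]$, with $Z'=\zeta_2-\zeta_1$.

\emph{Step 2: the exchanged pair.} Let $r$ be given by \eqref{prod} for this $Z$, and write $r=\beta\phi'Z+L$. The process $r$ vanishes on $[0,\frac12]$ and depends only on $Z|_{[0,1]}$. Hence
\begin{equation}\label{rsmall}
\|r(t)\|_2+\|L(t)\|_2+\|L'(t)\|_2\le C\omega,\qquad0\le t\le2.
\end{equation}
Define
\begin{align*}
\bar Y_1&=Y_1+\int_0^\cdot\phi\,dZ=(1-\phi)Y_1+\phi Y_2-I(\phi'Z),&\widetilde Y_1&=\bar Y_1+Ir,\\
\bar Y_2&=Y_2-\int_0^\cdot\phi\,dZ=\phi Y_1+(1-\phi)Y_2+I(\phi'Z),&\widetilde Y_2&=\bar Y_2-Ir.
\end{align*}
Then $\bar Y_1,\widetilde Y_1$ are small on $[0,b']$, and $\bar Y_2,\widetilde Y_2$ are small on $[0,b]$. On $[0,\frac12]$ we have $\widetilde Y_i=Y_i$. On $[\frac12,2]$ we have $d\bar Y_i=dB+\bar\zeta_idt$, where
$$\bar\zeta_1=(1-\phi)\zeta_1+\phi\zeta_2,\qquad\bar\zeta_2=\phi\zeta_1+(1-\phi)\zeta_2.$$
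By Lemma \ref{comm}, the paths $\widetilde x_i=\cI\widetilde Y_i$ are
$$\widetilde x_1=(1-\phi)x_1+\phi x_2,\qquad\widetilde x_2=\phi x_1+(1-\phi)x_2.$$
We use the convexity of $\Phi_T$ on $[0,1]$, and the identities $\widetilde x_1=x_2$, $\widetilde x_2=x_1$ after time $1$. They give
\begin{equation}\label{pot}
\int_0^{b'}\Phi_T(\widetilde x_1)+\int_0^b\Phi_T(\widetilde x_2)\le\int_0^b\Phi_T(x_1)+\int_0^{b'}\Phi_T(x_2).
\end{equation}
In the same way,
\begin{equation}\label{kin}
\int_{1/2}^{b'}\bar\zeta_1^2+\int_{1/2}^b\bar\zeta_2^2\le\int_{1/2}^b\zeta_1^2+\int_{1/2}^{b'}\zeta_2^2.
\end{equation}

\emph{Step 3: the cost of the exchange.} Let $\widetilde u_i=u_i$ on $[0,\frac12]$, let
$$\widetilde u_1=\bar\zeta_1+r+K\widetilde Y_1\ \text{ on }(\tfrac12,b'],\qquad\widetilde u_2=\bar\zeta_2-r\ \text{ on }(\tfrac12,b],$$
and let both vanish afterwards. These controls are adapted and square integrable. They satisfy $\widetilde Y_1=\cV(B+I\widetilde u_1)$ on $[0,b']$ and $\widetilde Y_2=S_a(B+I\widetilde u_2)$ on $[0,b]$. Apply Lemma \ref{control}(i) to $(F^1_{b'},\widetilde u_1)$ and $(F^2_b,\widetilde u_2)$. By \eqref{scale} and \eqref{pot}, inequality \eqref{goal} will follow from
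\begin{equation}\label{energy}
\frac12\ep\int_{1/2}^2(\widetilde u_1^2+\widetilde u_2^2)-\frac12\ep\Big[\int_{1/2}^bu_1^2+\int_{1/2}^{b'}u_2^2\Big]\le\theta\log\frac{b'}b+C\omega^2.
\end{equation}
Apply Lemma \ref{ito}(ii) to $\widetilde Y_1$ on $[0,b']$ and to $Y_1$ on $[0,b]$. Together with \eqref{kin} and \eqref{rsmall}, this bounds the left-hand side of \eqref{energy} by
$$\theta\log\frac{b'}b+\ep\int_{1/2}^{b'}r\bar\zeta_1\,dt-\ep\int_{1/2}^br\bar\zeta_2\,dt+C\omega^2.$$
Insert $r=\beta\phi'Z+L$. The two terms containing $L$ are $O(\omega^2)$, by Lemma \ref{ito}(i) applied to $\bar Y_1$ and $\bar Y_2$. Since $\bar\zeta_1-\bar\zeta_2=(2\phi-1)Z'$ and $\phi'$ is supported in $[0.6,0.9]$, the other two terms add up to
$$\beta\,\ep\int_{1/2}^1\phi'(2\phi-1)ZZ'\,dt=-\frac\beta2\int_{1/2}^1\big(\phi'(2\phi-1)\big)'\,\ep Z^2\,dt=O(\omega^2).$$
This proves \eqref{energy}, and $\omega^2=T^{-\delta_1}$. $\Box$

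\medskip
\noindent{\bf Proof of Proposition \ref{free}.} The process $W_\tau$ satisfies (A) with $h=0$. Decreasing $\delta_1$ if necessary, we may use \eqref{ex} for both $W_\tau$ and $X$. Put $\Delta_y(T)=\Lambda(T+y)-\Lambda(T)$ for $y\ge0$. For $W_\tau$, with $b=1$ and $b'=1+y/T$, \eqref{ex} reads
$$|\Delta_y(T)-\Delta_y(T')|\le CT^{-\delta_1},\qquad T\ge\max(1,y),\quad T/2\le T'\le T.$$
Summing over dyadic scales shows that $\Delta_y(T)$ has a limit as $T\to\infty$. It differs from that limit by at most $CT^{-\delta_1}$ when $T\ge\max(1,y)$. The limit is non-negative and additive in $y$, so it equals $\kappa^*y$ for some $\kappa^*\ge0$. Given $B|_{[0,T]}$, the process $W_\tau(T+\cdot)$ is a translate of a copy of $W_\tau$. Anderson's inequality therefore gives $\Delta_1(T)\ge\Lambda(1)>0$, and so $\kappa^*>0$.

Now use \eqref{ex} for $X$ with $a=0$ and $b=1$. The function $e(T)=\Lambda_X(T)-\kappa^*T-\theta\log T$ satisfies $|e(b'T)-e(T)|\le CT^{-\delta_1}$ for $1\le b'\le2$. A second dyadic summation completes the proof. $\Box$

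\medskip
\noindent{\bf Proof of \eqref{sup} for $X$.} For $q=\infty$ we have $\pr(\sup_{t\le1}|X(t)|\le\epsilon)=\exp\{-\Lambda_X(\epsilon^{-1/\tau})\}$. Apply Proposition \ref{free}. The case $X=W_\tau$ and \eqref{kappa} show that $\kappa^*=\kappa_\tau$. $\Box$

\subsection{Small ball probabilities under the $L^q$-norm}\label{s32}

For $q<\infty$ we have to invert a Laplace transform which is known only on the real axis. Log-concavity makes this possible.

\medskip
\noindent{\bf Proof of \eqref{Lq} for $X$.} Let $P(r)=\pr(\|X\|_{L^q[0,1]}\le r)$, $\nu=1/(1+q\tau)$ and $T=s^\nu$. By self-similarity and Proposition \ref{free},
\begin{equation}\label{lap}
\mathcal L(s):=\ep e^{-s\|X\|^q_{L^q[0,1]}}=e^{-\Lambda_X(T)}\sim e^{-c_X}T^{-\theta}e^{-\kappa^*T},\qquad s\to\infty.
\end{equation}
The function
$$\pi_s(r)=sqr^{q-1}e^{-sr^q}P(r)/\mathcal L(s),\qquad r>0,$$
is a probability density. It is log-concave because $P$ is log-concave and $q\ge1$. Let $\varrho_s$ have this density. For $x>-1$,
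$$\ep e^{-xs\varrho_s^q}=\frac{\mathcal L(s(1+x))}{(1+x)\mathcal L(s)}.$$
Take $x=y/\sqrt T$ with $y\in\mathbb R$ fixed. By \eqref{lap}, the logarithm of the right-hand side is
$$-\kappa^*\nu y\sqrt T+\tfrac12\sigma^2y^2+o(1),\qquad\sigma^2=\kappa^*\nu(1-\nu).$$
Hence $(s\varrho_s^q-\kappa^*\nu T)/\sqrt T$ converges in law to $N(0,\sigma^2)$.

Given $\epsilon$, choose $s$ so that $s\epsilon^q=\kappa^*\nu T$. Equivalently, $T=(\kappa^*\nu)^{1/(q\tau)}\epsilon^{-1/\tau}$. By the delta method, $\sqrt T(\varrho_s/\epsilon-1)$ converges in law to a centered normal variable with standard deviation $\sigma/(q\kappa^*\nu)$. If log-concave densities converge in law to a continuous density, then they converge uniformly \cite[Proposition 2]{CS}. Evaluating at $0$ gives
$$\frac{\epsilon\,\pi_s(\epsilon)}{\sqrt T}\to\frac{q\kappa^*\nu}{\sigma\sqrt{2\pi}}.$$
Since $\epsilon\pi_s(\epsilon)=q\kappa^*\nu Te^{-\kappa^*\nu T}P(\epsilon)/\mathcal L(s)$, we conclude that
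$$P(\epsilon)\sim\frac{e^{-c_X}}{\sigma\sqrt{2\pi}}\,T^{-\theta-1/2}e^{-\kappa^*(1-\nu)T}.$$
The coefficient of $\epsilon^{-1/\tau}$ in the exponent does not depend on $X$. By \eqref{kappa} it equals $-\kappa(\tau,q)$. This completes the proof of Theorem \ref{th3}. $\Box$

\subsection{Small ball probabilities for the weighted integrals}

It remains to verify (A) after a time change, and to compute $h(0)$.

\begin{lemma}\label{crit}
Suppose that $f(\xi)=f_\tau(\xi)|e^{\Psi(i\xi)}|^2$, where $\Psi$ is analytic in $\{\mathrm{Re}\,z>-2\delta\}$ for some $0<\delta<\frac12$ and is real on the real axis. Suppose also that
$$\Psi(z)=c_1z^{-1}+c_2z^{-2}+c_3z^{-3}+O(|z|^{-4})$$
as $z\to\infty$ in this half-plane. Then {\rm(A)} holds with $h(0)=c_1$.
\end{lemma}

\noindent{\bf Proof.} Write $\Psi(z)=\sum_{j=1}^3d_j(z+1)^{-j}+\Psi_0(z)$, with $d_1=c_1$ and $\Psi_0=O(|z|^{-4})$. Let $h_0(y)=\frac1{2\pi i}\int_{\mathrm{Re}\,z=-\delta}e^{zy}\Psi_0(z)dz$. Then $h_0\in C^2(\mathbb R)$, and $h_0,h_0',h_0''$ are $O(e^{-\delta y})$. Moving the contour to the right shows that $h_0=0$ for $y\le0$, so $\widehat h_0=\Psi_0$. The function $h(y)=(d_1+d_2y+d_3y^2/2)e^{-y}+h_0(y)$ satisfies $\widehat h=\Psi$ and has the required properties. $\Box$

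\medskip
\noindent{\bf Proof of Theorems \ref{th1} and \ref{th2}.} The Lamperti transform of $B_H$ has covariance
$$\tfrac12\big[e^{-Hy}+e^{Hy}\big(1-(1-e^{-y})^{2H}\big)\big],\qquad y\ge0.$$
By the beta integral and analytic continuation, its Laplace transform is
$$\frac12\Big[\frac1{z+H}+\frac1{z-H}-\frac{\Gamma(2H+1)\Gamma(z-H)}{\Gamma(z+H+1)}\Big].$$
Add the values at $z=\pm i\xi$ and use the reflection formula. The spectral density of the Lamperti transform of $a_H^{-1}B_H$ is then found to be
$$\frac1{2\pi}\frac{|\Gamma(i\xi-H)|^2}{|\Gamma(i\xi+\frac12)|^2}=f_H(\xi)|G_0(i\xi)|^2,\qquad G_0(z)=\frac{\Gamma(z+H)\Gamma(z+1-H)}{\Gamma(z+\frac12)^2}.$$
In the case $X_0=W_\lambda$, put $G_0=1$.

Applied to a self-similar process of index $\sigma>0$, the operators $I_\gamma$ and $J_{\alpha_i}$ act on the Lamperti transform as convolutions. The Laplace transforms of their kernels are $\Gamma(z+\sigma+1)/\Gamma(z+\sigma+\gamma+1)$ and $1/(z+\sigma+1-\alpha_i)$, respectively. Hence $R(t)=t^{\tau-\alpha}U(\log t)$, where $U$ is stationary with spectral density $|G(i\xi)|^2/(2\pi)$ and
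$$G(z)=g_\tau(z)\,G_0(z)\prod_{i=1}^m\frac{z+\lambda+i}{z+\lambda+i-A_i}.$$

Define $X(s)=\mu^\tau s^\tau U(\mu^{-1}\log s)$. This process is self-similar of index $\tau$, and its Lamperti transform has spectral density $|\mu^\beta G(i\mu\xi)|^2/(2\pi)$. Let $\Psi(z)=\log(\mu^\beta G(\mu z)/g_\tau(z))$. Since $A_i<\lambda+i$, this function is analytic in a half-plane $\{\mathrm{Re}\,z>-2\delta\}$ and real on the real axis. Stirling's series
$$\log\Gamma(z+x)=(z+x-\tfrac12)\log z-z+\tfrac12\log2\pi+\frac{x^2-x+1/6}{2z}+\cdots$$
gives expansions to all orders, beginning with
$$\log g_\tau(z)=-\beta\log z-\frac{\beta^2}{2z}+\cdots,\qquad\log G_0(z)=\frac Dz+\cdots.$$
So Lemma \ref{crit} applies, with
$$h(0)=\frac1\mu\Big(D+\sum_{i=1}^mA_i-\frac{\beta^2}2\Big)+\frac{\beta^2}2=2\theta,$$
where $\theta$ is given by \eqref{theta}.

Finally, $\mu(\tau+1/q)=\tau-\alpha+1/q$. The substitution $s=t^\mu$ therefore gives
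$$\|X\|_{L^q[0,T^\mu]}=\mu^{\tau+1/q}\|R\|_{L^q[0,T]},\qquad1\le q\le\infty.$$
Theorem \ref{th1} is Theorem \ref{th3} at the radius $\mu^{\tau+1/q}\epsilon$. Theorem \ref{th2} is the integral test for $X$ with the function $S\mapsto\psi(S^{1/\mu})/\mu$. $\Box$

\section{An application to the randomized play-the-winner rule}\label{s4}

In the urn of Wei and Durham \cite{WD}, which initially contains both white and black balls, each step consists of drawing a ball, returning it, and adding one more. The new ball has the drawn color with probability $p_W$ after a white draw and $p_B$ after a black draw, and has the other color otherwise. Let $Y_n$ count the white balls after $n$ steps and $N_n$ the white draws. Assume $0<p_W,p_B<1$ and $\rho:=p_W+p_B-1<\frac12$. Put $\bar v=(1-p_B)/(1-\rho)$ and $\sigma^2=\bar v(1-\bar v)$.

The strong approximation of Bai, Hu and Zhang \cite{BHZ} and Zhang and Hu \cite{ZH}, as stated in \cite[Section 4]{Zhang}, says that for some $\varepsilon>0$, almost surely,
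$$Y_n-n\bar v=\sigma G_1(n)+o(n^{1/2-\varepsilon}),\qquad N_n-n\bar v=\sigma G_2(n)+o(n^{1/2-\varepsilon}).$$
Here
$$G_1=\widetilde B+\rho\,t^\rho J_{\rho+1}\widetilde B,\qquad G_2=B^{(1)}+t^\rho J_{\rho+1}\widetilde B,\qquad\widetilde B=\rho B^{(1)}+\sqrt{1-\rho^2}\,B^{(2)},$$
with independent Brownian motions $B^{(1)},B^{(2)}$. Zhang \cite{Zhang} showed that $Y_n$ and $N_n$ obey Chung's law with the same constant. Their second terms differ.

\begin{corollary}
Let $M_n^{(1)}=\max_{j\le n}|Y_j-j\bar v|$ and $M_n^{(2)}=\max_{j\le n}|N_j-j\bar v|$. Then, almost surely,
$$\limsup_{n\to\infty}\frac1{\log_3n}\bigg\{\frac{\pi^2\sigma^2n}{8(M_n^{(i)})^2}-\log_2n\bigg\}=2-\theta_i,\qquad i=1,2,$$
where $\theta_1=\rho/2$ and $\theta_2=\frac12\big(\sqrt{5/4-\rho^2}+\rho-\frac12\big)$.
\end{corollary}

\noindent{\bf Proof.} Both $G_i$ are self-similar of index $\frac12$. On Lamperti transforms, the operator $t^\rho J_{\rho+1}$ is a convolution with Laplace transform $1/(z+\frac12-\rho)$. So for $G_i$,
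$$\frac{f(\xi)}{f_{1/2}(\xi)}=\frac{\xi^2+b_i^2}{\xi^2+(\frac12-\rho)^2},\qquad b_1=\tfrac12,\quad b_2=\sqrt{5/4-\rho^2}.$$
Lemma \ref{crit} gives (A) with $h(0)=b_i-\frac12+\rho=2\theta_i$. Hence \eqref{second} holds for $G_i$, with $\kappa_{1/2}=\pi^2/8$.

By \eqref{cov}, the oscillation of $G_i$ on $[n,n+1]$ is a.s.\ $O(\sqrt{\log n})$. Taking $\varepsilon<\frac12$, it follows that $M_n^{(i)}/\sigma$ and $\sup_{t\le T}|G_i(t)|$ differ by $O(n^{1/2-\varepsilon})$ for $n\le T\le n+1$. By \eqref{second}, the latter is eventually at least $c\sqrt{n/\log_2n}$. Replacing one by the other changes the expression in braces by $o(1)$. $\Box$

\end{document}
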